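\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{.5em}{#3}
\theoremstyle{named}
\newtheorem*{namedtheorem}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\q}{\mathfrak q}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Automorphisms of the unramified covers of $X_{ns}(p)$]{On the automorphisms of the unramified covers of non-split Cartan modular curves}
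\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G35, 11G18, 20H10}
\keywords{modular curves, automorphisms, commensurators, liftings of Frobenius}

\begin{abstract}
Let $p\ge 37$ be a prime. We prove that every automorphism of every finite unramified cover of the non-split Cartan modular curve $X_{ns}(p)$ is modular, and that so is every isomorphism between two such covers. We do this by determining the commensurator of the surface group that uniformizes $X_{ns}(p)$. We also prove that isomorphisms between unramified covers are modular for all congruence modular curves of sufficiently large genus, with no condition on the level.
\end{abstract}

\maketitle

\section*{Introduction}

A modular curve is the compactification of a quotient of the upper half plane $\HH$, and one can ask how much of this description the compact curve remembers. The usual form of the question is whether its automorphisms come from $\HH$. In this paper we ask the same of all its finite unramified covers at once.

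Let $\Gamma\subset\SL_2(\Z)$ be a congruence subgroup containing $-1$, and suppose that the compact curve $X_\Gamma$ has genus at least $2$. By an \emph{unramified cover} of $X_\Gamma$ we mean a connected finite cover which is unramified everywhere, including at the cusps. It has the form $X_{\Gamma'}$ for a subgroup $\Gamma'\subset\Gamma$ of finite index, which in general is not a congruence subgroup. An isomorphism between two such covers is \emph{modular} if it is induced by an element of $\SL_2(\R)$. As a compact Riemann surface, $X_\Gamma$ is also a quotient $\HH/\Pi$ by a torsion-free cocompact lattice $\Pi\subset\PSL_2(\R)$. The isomorphisms between unramified covers are the maps induced by the commensurator $\Comm(\Pi)$.

Our main case is the curve $X_{ns}(p)$ attached to a non-split Cartan subgroup of $\mathrm{GL}_2(\F_p)$. It has a modular involution $w$, with quotient $X_{ns}^+(p)$. The curve $X_{ns}(11)$ has non-modular automorphisms \cite{DFGS}. Building on the method of Kenku and Momose \cite{KenMom}, Dose \cite{Dose} proved that the automorphisms of $X_{ns}(p)$ preserve the cusps for $p\ge37$ (for $p\ge29$ in the published version), and that they are modular if moreover $p\equiv1\bmod12$. After work of Gonz\'alez \cite{Gon} on $p\le31$, Dose, Lido and Mercuri \cite{DLM22} proved that $\Aut(X_{ns}(p))=\langle w\rangle$ and $\Aut(X_{ns}^+(p))=1$ for all $p\ge13$. They also treated Cartan curves of level at least $10^{400}$ and, in \cite{DLM26}, all geometrically connected curves $X_H$ of prime level greater than $311$. In the latter paper they conjecture that every geometrically connected $X_H$ of large genus has only modular automorphisms.

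These results concern the cover of degree one. They rest on the action of Hecke operators on the Jacobian, which is not available for non-congruence covers. We prove the following

\begin{namedtheorem}[Theorem \ref{main}]
Let $p\ge37$ or $p=13$. Every isomorphism between two unramified covers of $X_{ns}(p)$ is induced by an element of $\SL_2(\Z)$. The lattice $\Pi$ is not arithmetic. If $p\equiv1\bmod 12$, its commensurator is the triangle group $\Delta(2,3,p)$. Otherwise $\Pi$ has index $2$ in its commensurator, and every isomorphism between unramified covers lies over the identity or over $w$.
\end{namedtheorem}

\begin{namedtheorem}[Theorem \ref{general}]
There is a constant $g_0$ such that, for every congruence subgroup $\Gamma$ for which $X_\Gamma$ has genus at least $g_0$, every isomorphism between two unramified covers of $X_\Gamma$ is modular. In particular $\Pi$ is not arithmetic.
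\end{namedtheorem}

The conjecture of \cite{DLM26} is the case of the trivial cover in the second theorem. The first theorem is false for $p=11$. We do not settle it for the five primes $17,19,23,29,31$.

Both proofs work at an auxiliary prime $\ell$ of good reduction. The canonical lifting of Frobenius on $X_\Gamma$ has poles only at supersingular points, and when $\ell$ is small no other lifting has so few poles. Hence it is preserved by every unramified correspondence with good reduction, and so are the cusps (Sections \ref{secFrob} and \ref{secRig}). The differential that we attach to a lifting is due to Ihara \cite{Ihara}, and the uniqueness argument is close to that for the Hodge filtration of an indigenous bundle in \cite{Moc96}. An arbitrary unramified correspondence need not have good reduction. To deal with this we attach to $X_\Gamma$ a canonical orbifold quotient (Section \ref{secComm}), and we study its reduction (Section \ref{secRed}) with a theorem of Raynaud, used as in Mazur's work \cite{Mazur}. Section \ref{secNs} determines this quotient for $X_{ns}(p)$. There we use the triviality of $\Aut(X_{ns}^+(p))$ from \cite{DLM22}.

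\section{Unramified covers and the commensurator}\label{secComm}

Let $X=X_\Gamma=\HH/\Pi$ have genus $g\ge2$. Let $N$ be the level of $\Gamma$ and $\mu=[\SL_2(\Z):\Gamma]$. Define $m\colon X\to\{1,2,3,\infty\}$ to be $\infty$ at the cusps, $i$ at the elliptic points of order $i$, and $1$ elsewhere. If $e_i$ is the number of points where $m=i$, then
\begin{equation}\label{genus}
12(g-1)=\mu-3e_2-4e_3-6e_\infty .
\end{equation}
Let $\mathcal M\subset\PSL_2(\R)$ be the group preserving the pull-back of $m$ along $\HH\to\HH/\Pi$. It preserves a discrete set with more than one point, so it is discrete, and it contains $\Pi$ with finite index.

\begin{lem}\label{translate}
All isomorphisms between unramified covers of $X$ are modular if and only if $\Comm(\Pi)=\mathcal M$.
\end{lem}
\begin{proof}
(Compare \cite[Section 3]{Dose}.) If $\pi\colon X_{\Gamma'}\to X$ is unramified, then $\HH\to\HH/\Gamma'$ is the universal cover of the orbifold defined on $X_{\Gamma'}$ by $m\circ\pi$. So an isomorphism is modular exactly when it respects these functions.
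\end{proof}

The lattices $\Lambda\supset\Pi$ correspond to the finite maps $X\to O=\HH/\Lambda$ whose ramification index is constant on each fibre. The indices $a_1,\dots,a_r\ge2$ over the branch points are the \emph{periods} of $\Lambda$. They divide $n=[\Lambda:\Pi]$, and
\begin{equation}\label{RH}
2g-2=n\chi,\qquad \chi=2g(O)-2+\sum_i(1-1/a_i)\ge 1/42 .
\end{equation}
We call $\Lambda$ \emph{invariant} if the subfield $\C(O)$ is stable under every automorphism of the field $\C(X)$ that maps $\C$ onto itself.

By Margulis' theorem \cite{Margulis}, either $\Comm(\Pi)$ is a lattice or $\Pi$ is arithmetic. In the second case there are a totally real field $L$ and a quaternion algebra $D$ over $L$, split at one real place, such that $\Comm(\Pi)=D^\times_+/L^\times$, where $+$ denotes positive norm \cite{Borel}. For a finite prime $\q$ of $L$ at which $D$ splits, let $\mathcal T_\q$ be the tree of $\PGL_2(L_\q)$.

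\begin{prop}\label{canonical}
There is an invariant lattice $\Lambda_X$, containing the normalizer of $\Pi$, with the following properties. If $\Pi$ is not arithmetic, then $\Lambda_X=\Comm(\Pi)$. If $\Pi$ is arithmetic, then $\Lambda_X$ is the stabilizer in $\Comm(\Pi)$ of a family of points $c_\q\in\mathcal T_\q$, almost all of them vertices, and it contains the image of the norm one group of an Eichler order of squarefree level.
\end{prop}
\begin{proof}
In the first case $\Comm(\Pi)$ is the largest lattice containing $\Pi$; its quotient is the hyperbolic core of \cite{Moc98}. It is invariant because having constant ramification index on fibres is an algebraic condition.

Let $\Pi$ be arithmetic. Let $\Omega$ be the union of the function fields of the unramified covers of $X$. The group $\widehat G=\Aut(\Omega/\C)$ has the compact open subgroup $\widehat\Pi=\Gal(\Omega/\C(X))$. Every element of $\widehat G$ induces an isomorphism between unramified covers, so $\widehat G=\Comm(\Pi)\widehat\Pi$. The map from $\Comm(\Pi)$ to the restricted product $\prod'_\q\PGL_2(L_\q)$ extends continuously to $\widehat G$. The extension is proper, because the stabilizer of a maximal order is commensurable with $\Pi$. Thus its kernel $C$ is compact and its image $\widehat G/C$ is closed. By strong approximation the image contains every $\PSL_2(L_\q)$.

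Taking commutators, we see that every nontrivial normal subgroup of $\widehat G/C$ contains some $\PSL_2(L_\q)$. So $C$ is the largest compact normal subgroup of $\widehat G$, and the $\PSL_2(L_\q)$ are the minimal normal subgroups of $\widehat G/C$. The vertices of $\mathcal T_\q$ are the maximal compact subgroups of $\PSL_2(L_\q)$, and two of them are adjacent when their intersection has the least possible index. Therefore the collection of trees, with the action of $\widehat G$, is determined by the topological group $\widehat G$.

The image of $\widehat\Pi$ is compact and open in $\widehat G/C$. Hence its fixed set in the geometric tree $\mathcal T_\q$ is nonempty and bounded, and for almost all $\q$ it is the vertex of a given maximal order. Let $c_\q$ be the centre of this set, which is a vertex or the midpoint of an edge. The $c_\q$ define an Eichler order of squarefree level, and their stabilizer $\Lambda_X$ is its normalizer. This is a lattice, and it contains the normalizer of $\Pi$. An automorphism of $\C(X)$ preserving $\C$ extends to $\Omega$ and normalizes $\widehat G$ and $\widehat\Pi$. So it permutes the $c_\q$ and normalizes their stabilizer in $\widehat G$, whose fixed field is $\C(\HH/\Lambda_X)$.
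\end{proof}

\section{Liftings of Frobenius on modular curves}\label{secFrob}

Let $\ell$ be an odd prime, $k=\overline{\F}_\ell$, $W=W(k)$ and $K=W[1/\ell]$. Let $\sigma$ be the Frobenius of $W$, and fix an isomorphism $\overline K\cong\C$. A \emph{$W$-curve} is a smooth proper curve over $W$ with connected fibres.

A \emph{lifting of Frobenius} on a $W$-curve $\mathcal Z$ is an endomorphism $\varphi$ of the completed local ring at the generic point of $\mathcal Z_k$ that reduces to the $\ell$-th power map. It extends uniquely along any finite map of $W$-curves that is separable on the special fibre. For $z\in\mathcal Z(k)$, let $A=W[[t]]$ be the completed local ring at $z$, and let $B$ be the $\ell$-adic completion of $A[1/t]$. Then $\varphi$ extends to $B$, and we write
$$\varphi(t)=t^\ell+\ell x,\qquad x\in B .$$
Bars denote reduction modulo $\ell$, and primes denote $d/dt$. If $u\in A$ and $\varphi(u)=u^\ell+\ell y$, Taylor's formula gives
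\begin{equation}\label{change}
\bar y\in(\bar u')^\ell\,\bar x+k[[t]] .
\end{equation}
So the order of the pole of $\bar x$ does not depend on $t$. We call it the order of the \emph{pole of $\varphi$} at $z$. By the chain rule,
$$\zeta_\varphi=\overline{\varphi(t)'/\ell}\;(dt)^{1-\ell}=(t^{\ell-1}+\bar x')(dt)^{1-\ell}$$
is a well defined nonzero rational section of the $(1-\ell)$-th power of the canonical bundle of $\mathcal Z_k$. Put
$$\delta(z)=\ell-1-\ord_z\zeta_\varphi ,$$
so that $\zeta_\varphi$ is a unit times $t^{-\delta(z)}(dt/t)^{1-\ell}$. Under pull-back by a tame map, $\delta$ is multiplied by the ramification index. The poles of $\varphi$ and the section $\zeta_\varphi$ depend only on $\varphi$ modulo $\ell^2$.

\begin{lem}\label{degree}
Let $\varphi_1,\varphi_2$ be liftings of Frobenius on $\mathcal Z$ that agree modulo $\ell^j$, with $j\ge1$, but not modulo $\ell^{j+1}$. Then the orders of the poles of $\ell^{-j}(\varphi_1(t)-\varphi_2(t))\bmod\ell$, summed over all $z$, add up to at least $\ell(2g(\mathcal Z)-2)$.
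\end{lem}
\begin{proof}
The map $s=\ell^{-j}(\varphi_1-\varphi_2)\bmod\ell$ is additive on $k(\mathcal Z_k)$ and satisfies $s(ab)=a^\ell s(b)+b^\ell s(a)$. So it is a nonzero rational section of the Frobenius pull-back of the tangent bundle, which has degree $-\ell(2g(\mathcal Z)-2)$.
\end{proof}

Suppose now that $\ell\nmid N$. Then $X$ is the generic fibre of a $W$-curve $\X$, the quotient of the modular curve $\X(N)$ by $\Gamma/{\pm\Gamma(N)}$ \cite{KatzMazur}. For a non-cuspidal $z\in\X(k)$, let $e(z)$ be the order of the stabilizer of a point of $\X(N)(k)$ over $z$. Let $S$ be the set of supersingular points with $e(z)=1$, and let $s_\ell=\#S$. The Deuring--Eichler formula reads
\begin{equation}\label{mass}
\sum_{z\text{ supersingular}}\frac1{e(z)}=\frac{(\ell-1)\mu}{12}.
\end{equation}

Division by the canonical subgroup defines a lifting of Frobenius $\varphi$ on $\X(N)$, the Deligne--Tate map \cite[Chapter 3 and Appendix 2]{Katz73}. It preserves $A$ at ordinary points and at cusps. There it is given by $q\mapsto q^\ell$, where $q=1+t$ is the Serre--Tate parameter \cite{Katz81}, respectively $q=t$ is the $N$-th root of the Tate parameter. It commutes with $\SL_2(\Z/N\Z)$, so it descends to the \emph{canonical lifting} $\varphi$ on $\X$.

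We need to describe $\varphi$ at a supersingular point of $\X(N)$. Let $H$ be the first de Rham cohomology of the universal elliptic curve over $A$, with the Gauss--Manin connection $\nabla=\nabla_{d/dt}$. The Kodaira--Spencer map is an isomorphism and units of $A$ are squares. So the Hodge line has a generator $\omega$ with $\langle\omega,\nabla\omega\rangle=1$, and then $\nabla^2\omega=Q\omega$ for some $Q\in A$. For every lifting of Frobenius $\theta$ on $B$, the crystalline Frobenius is a $\theta$-linear endomorphism $F_\theta$ of $H\otimes B$ with
$$\nabla F_\theta=\theta(t)'F_\theta\nabla,\qquad\langle F_\theta\cdot,F_\theta\cdot\rangle=\ell\,\theta\langle\cdot,\cdot\rangle,\qquad F_\theta\omega\equiv0\bmod\ell .$$
Let $\Phi_\theta\in\SL_2(B)$ be the matrix whose columns are the coordinates of $\ell^{-1}F_\theta\omega$ and $F_\theta\nabla\omega$ in the basis $\omega,\nabla\omega$.

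The lifting $\psi$ with $\psi(t)=t^\ell$ preserves $A$, so
$$\Phi_\psi=\begin{pmatrix}a&b\\c&h\end{pmatrix}\in\SL_2(A).$$
Here $\bar h$ is the Hasse invariant, which has a simple zero by Igusa's theorem. Hence $c$ is a unit. For the canonical lifting, $F_\varphi$ is induced by an isogeny, so $F_\varphi\omega=\ell\alpha\omega$ for some $\alpha\in B$. Applying $\nabla$ twice and using $\det\Phi_\varphi=1$, we find that $\alpha$ is a unit and
\begin{equation}\label{alpha}
\alpha^2=\frac{\varphi(t)'}{\ell},\qquad\Phi_\varphi=\begin{pmatrix}\alpha&\alpha'/\alpha^2\\0&1/\alpha\end{pmatrix},\qquad Q=\alpha\,(1/\alpha)''+\ell^2\alpha^4\varphi(Q).
\end{equation}
The two Frobenius maps are related by $F_\varphi=\sum_{i\ge0}\frac{(\ell x)^i}{i!}F_\psi\nabla^i$. As $\ell$ is odd, $\ell^{i-2}/i!$ lies in $\Z_\ell$ for $i\ge2$ and tends to $0$. Therefore
\begin{equation}\label{taylor}
\Phi_\varphi=\Phi_\psi\left(\begin{pmatrix}1&0\\x&1\end{pmatrix}+\ell\,\Theta\right),
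\end{equation}
where the entries of $\Theta$ are universal $\ell$-adically convergent series, with coefficients in $\Z_\ell$, in $x$ and $\psi(Q),\psi(Q'),\dots$. The lower left entry of \eqref{taylor} gives
\begin{equation}\label{pole}
c+hx+\ell\,(c\,\Theta_{11}+h\,\Theta_{21})=0 .
\end{equation}

\begin{prop}\label{local}
Let $\varphi$ be the canonical lifting on $\X$.
\begin{enumerate}
\item It has a simple pole at each point of $S$ and no other pole. On $S$ we have $\delta=\ell+1$.
\item Let $\ell\ge5$. Then $\delta(z)$ equals $0$ at cusps, $(\ell-1)/e(z)$ at ordinary points, and $(\ell+1)/e(z)$ at supersingular points.
\item Let $\ell\ge5$. The cusps of $X$ reduce bijectively to the cusps of $\X_k$, and the elliptic points of order $i$ to the points with $e(z)=i$. If $z$ is a cusp, or is ordinary with $e(z)>1$, then the cusp or elliptic point over $z$ is the only $W$-point of $A$ whose ideal is stable under $\varphi$.
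\end{enumerate}
\end{prop}
\begin{proof}
On $\X(N)$, equation \eqref{pole} shows that $\bar x=-\bar c/\bar h$ has a simple pole at each supersingular point. So $\delta=\ell+1$ there. At ordinary points and at cusps there is no pole, and $\delta$ is $\ell-1$ and $0$ respectively. If $e(z)>1$, a parameter $u$ of $\X$ at $z$ satisfies $\bar u'(0)=0$, so $\varphi$ has no pole at $z$ by \eqref{change}. This proves (1).

For $\ell\ge5$ the map $\X(N)\to\X$ is tame, which gives (2). Locally it has the form $u=t^e$, with the stabilizer acting on $t$ by roots of unity. This gives the bijections in (3), the special point being $u=0$. At a cusp $\varphi(t)=t^\ell$, and at an ordinary point with $e>1$ the series $\varphi(t)$ has no constant term, because $\varphi$ commutes with the stabilizer. So the ideal $(u)$ is stable. Finally, $(u-\beta)$ is stable if and only if $\beta=\sigma^{-1}(\varphi(u)|_{u=\beta})$. The right side is a contraction of $\ell W$, so there is only one such $\beta$.
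\end{proof}

\section{Unramified correspondences with good reduction}\label{secRig}

We call an odd prime $\ell\nmid N$ \emph{admissible} if $s_\ell<\ell(g-1)$. By \eqref{genus} and \eqref{mass}, this holds whenever
\begin{equation}\label{adm}
\ell\,(3e_2+4e_3+6e_\infty)<\mu .
\end{equation}
In this section $\pi_1,\pi_2\colon\mathcal Z\to\X$ are finite \'etale maps of $W$-curves. They have the same degree $d$. Let $\varphi_i$ be the pull-back of the canonical lifting by $\pi_i$.

\begin{prop}\label{first}
If $\varphi_1\not\equiv\varphi_2\bmod\ell^2$, then
$$\#(\pi_1^{-1}S\cap\pi_2^{-1}S)\le2d\,(s_\ell-\ell(g-1)).$$
In particular $\varphi_1\equiv\varphi_2\bmod\ell^2$ if $\ell$ is admissible.
\end{prop}
\begin{proof}
The poles of $(\varphi_1-\varphi_2)/\ell$ are simple and lie in $\pi_1^{-1}S\cup\pi_2^{-1}S$. By Lemma \ref{degree} this union has at least $\ell d(2g-2)$ elements.
\end{proof}

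\begin{prop}\label{exact}
If $\ell\equiv1\bmod12$ is admissible, then $m\circ\pi_1=m\circ\pi_2$ on the generic fibre.
\end{prop}
\begin{proof}
The invariants $0$ and $1728$ are ordinary modulo $\ell$, so $S$ is the whole supersingular locus. By Proposition \ref{first} the two liftings have the same poles, that is, $\pi_1^{-1}S=\pi_2^{-1}S$.

We claim that $\varphi_1=\varphi_2$. Otherwise let $j\ge2$ be maximal with $\varphi_1\equiv\varphi_2\bmod\ell^j$. Outside $\pi_1^{-1}S$ both liftings preserve $A$, so $\ell^{-j}(\varphi_1-\varphi_2)$ has no pole there. At a point of $\pi_1^{-1}S$, fix a parameter $t$ and use the notation of Section \ref{secFrob}, with an index $i$ for the elliptic curve coming from $\pi_i$.

Modulo $\ell^{j-1}$ we have $x_1\equiv x_2$, hence $\alpha_1\equiv\pm\alpha_2$ by \eqref{alpha}. The last equation of \eqref{alpha} gives $Q_1-Q_2\equiv\ell^2\alpha_1^4\varphi_1(Q_1-Q_2)$, so $Q_1\equiv Q_2$ and $\Theta_1\equiv\Theta_2$. By \eqref{alpha} and \eqref{taylor}, the two matrices $\Phi_\psi$ are then congruent up to sign. Changing the sign of $(c_2,h_2)$ does not affect \eqref{pole}, so we may assume that $c_1-c_2$ and $h_1-h_2$ lie in $\ell^{j-1}A$. Subtracting the two equations \eqref{pole}, we obtain
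$$h_1(x_1-x_2)\equiv-(c_1-c_2)-(h_1-h_2)x_2\pmod{\ell^j}.$$
Since $\bar h_1$ has a simple zero and $\bar x_2$ a simple pole, $\ell^{1-j}(x_1-x_2)\bmod\ell$ has a pole of order at most $2$. Lemma \ref{degree} now gives $2ds_\ell\ge\ell d(2g-2)$, which contradicts admissibility.

So $\varphi_1=\varphi_2$. The five values $0$, $\ell+1$, $\ell-1$, $(\ell-1)/2$, $(\ell-1)/3$ of $\delta$ are distinct. Hence, by Proposition \ref{local}, the lifting $\varphi_i$ determines the function $m\circ\pi_i$.
\end{proof}

\section{Reduction of orbifold quotients}\label{secRed}

In this section $\ell$ is odd and $\X$ is any $W$-curve of genus at least $2$, with geometric generic fibre $X=\HH/\Pi$. We use the following facts.
\begin{itemize}
\item[(A)] An isomorphism between the geometric generic fibres of two $W$-curves of genus at least $2$ extends over $W$. A nontrivial automorphism stays nontrivial on the special fibre \cite[Theorem 1.11]{DM}.
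\item[(B)] An unramified Galois cover of $X$ of degree prime to $\ell$ extends to a finite \'etale cover of $\X$ \cite[Expos\'e X]{SGA1}.
\item[(C)] If $\X_K\to Y$ is a finite map over $K$ to a curve of positive genus, then it extends to a finite map of $W$-curves \cite[Corollary 4.10]{LL}.
\item[(D)] A closed immersion of abelian varieties over $K$ with good reduction extends to a closed immersion of abelian schemes over $W$. This is Raynaud's theorem \cite[\S7.5, Theorem 4]{BLR}. It applies because the absolute ramification index is $1<\ell-1$.
\end{itemize}

Let $\Lambda\supset\Pi$ be a lattice and $O=\HH/\Lambda$. Let $\widetilde\Pi$ be the largest normal subgroup of $\Lambda$ contained in $\Pi$. We say that $\Lambda$ is \emph{good at $\ell$} if the unramified cover $\HH/\widetilde\Pi\to X$ extends to a finite \'etale cover $\widetilde\X\to\X$. In that case $G=\Lambda/\widetilde\Pi$ acts on $\widetilde\X$ by (A).

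\begin{lem}\label{tame}
If $\Lambda$ is good at $\ell\ge5$, then the stabilizers in $G$ of the points of $\widetilde\X(k)$ are cyclic of order prime to $\ell$. In particular the periods of $\Lambda$ are prime to $\ell$.
\end{lem}
\begin{proof}
It suffices to show that no element $\gamma$ of order $\ell$ fixes a point. If it does, then by (A) the series $f=\gamma(t)-t\in W[[t]]$ has reduction of some finite order $r\ge2$. By Weierstrass preparation $f$ has a root $t_0$ of valuation at least $1/r$, where $\ell$ has valuation $1$. Then $f'(t_0)$ has valuation at least $(r-1)/r\ge1/2$. But $1+f'(t_0)$ is the multiplier of $\gamma$ at a fixed point in characteristic zero, so it is a primitive $\ell$-th root of unity. Hence $f'(t_0)$ has valuation $1/(\ell-1)<1/2$, a contradiction.
\end{proof}

\begin{prop}\label{good}
Suppose that $\C(O)$ is stable under $\Gal(\overline K/K)$, and that $\Lambda$ has a normal subgroup $\Lambda'$ of finite index prime to $\ell$ such that $\HH/\Lambda'$ has genus at least $2$. Then $\Lambda$ is good at $\ell$. If $\ell\ge5$, genus at least $1$ suffices.
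\end{prop}
\begin{proof}
Replace $\Lambda'$ by the intersection of all normal subgroups of $\Lambda$ whose index is prime to $\ell$ and at most $r=[\Lambda:\Lambda']$. By (B), the cover $X'=\HH/(\Pi\cap\Lambda')$ extends to a finite \'etale cover $\X'$ of $\X$. Put $Y_0=\HH/\Lambda'$. Its function field is the compositum of the Galois subextensions of $\C(X')/\C(O)$ of degree prime to $\ell$ and at most $r$. So $X'\to Y_0$ is defined over $K$. Let $Y_{i+1}$ be the largest abelian unramified cover of $Y_i$ through which $X'\to Y_i$ factors. These curves and maps are defined over $K$, and the sequence stops at some $Y_s$.

Let $v$ be the valuation of $K(X')$ given by the special fibre. We say that a map between two of the curves $X',X,Y_i,O$ has \emph{separable reduction} if the corresponding extension of residue fields of $v$ is separable and has the same degree as the map.

If $X\to O$ has separable reduction, then $\Lambda$ is good. Indeed, $v$ is then the only valuation of $K(X)$ over its restriction to $K(O)$, and it is unramified. This remains true after a finite extension $K'/K$, which we choose so that the Galois closure $\HH/\widetilde\Pi$ and its automorphisms are defined over $K'$. So the normalization of $\X_{\mathcal O_{K'}}$ in the Galois closure is \'etale in codimension one. It is \'etale by purity, and finite \'etale covers of $\X_{\mathcal O_{K'}}$ come from $\X$.

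The map $X'\to Y_s$ factors through no nontrivial cyclic unramified cover of $Y_s$. Hence pull-back is a closed immersion of Jacobians. By (C) the map extends to a finite map of $W$-curves, and by (D) pull-back is still a closed immersion on the special fibres. Pull-back by an inseparable map factors through the Verschiebung, which has nontrivial kernel. Therefore $X'\to Y_s$ has separable reduction.

If $Y_0$ has genus at least $2$, then the maps $Y_{i+1}\to Y_i$ and $Y_0\to O$ are quotients by groups that act faithfully on the special fibres, by (A) and (C). So they have separable reduction. Then so do $X'\to O$ and $X\to O$, and we are done.

If $Y_0$ has genus $1$ and $\ell\ge5$, apply the purity argument to $X'\to Y_s$. By Lemma \ref{tame} the ramification indices of this map are prime to $\ell$. They are the periods of $\Lambda'$, and by \eqref{RH} there is at least one period $a$. Take an unramified double cover of $Y_0$, and then a cyclic cover of degree $a$ totally ramified over two points of period $a$ and unramified elsewhere. This gives a subnormal subgroup of $\Lambda$, of index prime to $\ell$ and of genus at least $2$. The intersection of its conjugates has the same two properties, so the previous case applies.
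\end{proof}

A tuple $(b_1,\dots,b_s)$ of integers $b_i\ge2$ \emph{occurs} in $\Lambda$ if the $b_i$ divide the periods at $s$ distinct branch points. It is \emph{spherical} if $\sum(1-1/b_i)<2$. Thus the spherical tuples are those with at most two entries and, up to order, $(2,2,b)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$.

\begin{cor}\label{criterion}
Let $\Lambda\supset\Pi$ be invariant.
\begin{enumerate}
\item Let $\ell\ge5$. If $g(O)>0$, or if a non-spherical tuple with entries prime to $\ell$ occurs, then $\Lambda$ is good at $\ell$. In particular this holds if $\ell\nmid[\Lambda:\Pi]$.
\item Let $\ell=3$. If $g(O)=0$ and $(2,5,b)$ occurs for some $b\in\{4,5,7,13,158\}$, then $\Lambda$ is good at $3$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) If $g(O)>0$, take $\Lambda'=\Lambda$. Otherwise, by Riemann--Hurwitz, it is enough to find elements of orders $b_1,\dots,b_s$ with product $1$ in a group of order prime to $\ell$. We follow Macbeath \cite{Macbeath}. Choose a prime $q$ with $q\equiv1\bmod2b_1\cdots b_s$ and $q\equiv2\bmod\ell$, so that $\ell\nmid\#\PSL_2(\F_q)$. Say that a matrix in $\SL_2(\F_q)$ has type $b$ if its eigenvalues have order $2b$. Its image in $\PSL_2(\F_q)$ then has order $b$. The trace of
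$$\begin{pmatrix}\beta&1\\0&\beta^{-1}\end{pmatrix}\begin{pmatrix}\gamma&0\\y&\gamma^{-1}\end{pmatrix}$$
takes every value as $y$ varies, and matrices with the same trace $\ne\pm2$ are conjugate under $\mathrm{GL}_2(\F_q)$. So a matrix of type $b_i$ is a product of two matrices of any prescribed types $b_j,b_{j'}$. Since $s\ge3$, induction gives the required elements.

(2) The Suzuki group $\mathrm{Sz}(8)$ has order $2^6\cdot5\cdot7\cdot13$. By \cite{Atlas}, its irreducible characters that do not vanish on the elements of order $5$ have degrees $1,14,14,64,91$. They take the values $\pm1$ on those elements and the values $1,-2,-2,0,-5$ on involutions. On elements of order $4$, $7$ or $13$ they have absolute value at most $2$. Since $1-2\cdot\frac{4}{14}-\frac{10}{91}>0$, Frobenius' formula gives elements of orders $2,5,b$ with product $1$ for $b=4,5,7,13$. The resulting cover has genus at least $2$.

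For $b=158$, the double cover of $O$ branched at the first and third points has genus $0$, and $(5,5,79)$ occurs in it. In its cyclic cover of degree $5$ branched at the first two points, $(79,79,79)$ occurs. A cyclic cover of degree $79$ branched at these three points has genus $39$. The Galois closure of this tower has degree prime to $3$.
\end{proof}

\section{Orbifold quotients of $X_{ns}(p)$}\label{secNs}

In this section $X=X_{ns}(p)$, with $p\ge41$ and $p\not\equiv1\bmod12$. Recall from \cite{Baran} that
$$\mu=p(p-1),\qquad e_\infty=p-1,\qquad e_2=1-\Big(\frac{-1}p\Big),\qquad e_3=1-\Big(\frac{-3}p\Big),$$
and that $w$ has fixed points. In particular $X$ has elliptic points. Let $\Pi^+\supset\Pi$ be the lattice with $\HH/\Pi^+=X_{ns}^+(p)$. Put $\Lambda=\Lambda_X$, $O=\HH/\Lambda$ and $n=[\Lambda:\Pi]$. Since $\Lambda\supset\Pi^+$, some period of $\Lambda$ is even. We shall prove that $n=2$.

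By \eqref{adm}, the primes $3$ and $5$ are admissible, $7$ is admissible for $p\ge47$, and $11$ is admissible for $p\ge71$. The invariant $1728$ is supersingular modulo $7$ and $11$. So \eqref{mass} gives $s_7=902<7\cdot129$ for $p=43$, and $s_{11}=3684<11\cdot335$ for $p=67$. Hence \emph{$7$ is admissible for $p\ge43$, and $11$ is admissible for $p\ge67$}.

In characteristic $3$ there is one supersingular curve $E$, and $s_3$ is the number of free orbits of $\Aut(E)/\{\pm1\}\cong S_3$ on its $\mu$ level structures. The stabilizers are cyclic, as the Cartan subgroup is, and an element of order $i$ has $e_i$ fixed points. So $s_3=(\mu-3e_2-e_3)/6$, and we get the following values.
$$\begin{array}{c|ccccc}
p&41&43&47&53&59\\\hline
2g-2&232&258&312&406&510\\
s_3&273&300&359&459&569
\end{array}$$

When $\Lambda$ is good at $\ell$, let $G_\ell\subset G$ be the subgroup that preserves modulo $\ell^2$ the pull-back of the canonical lifting to $\widetilde\X$. It contains $\Pi^+/\widetilde\Pi$, because $w$ comes from $\SL_2(\Z)$. Let $n_\ell$ be the index of $\Pi/\widetilde\Pi$ in $G_\ell$. If $\ell$ is admissible, then $n_\ell=n$: apply Proposition \ref{first} to the projection $\pi\colon\widetilde\X\to\X$ and to $\pi\circ\gamma$, for $\gamma\in G$.

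\begin{lem}\label{orbits}
Suppose that $\Lambda$ is good at $\ell$.
\begin{enumerate}
\item If $\ell=3$, then the prime-to-$6$ part of $n$ divides $s_3$.
\item If $\ell=5$ and $p\not\equiv11\bmod12$, or if $\ell=7$ and $p\equiv2\bmod3$, then $n_\ell=2$.
\item If $\ell\in\{5,7,11\}$ is admissible, then $n=2$.
\end{enumerate}
\end{lem}
\begin{proof}
If $\Sigma\subset\X(k)$ is finite and $\pi^{-1}\Sigma$ is stable under $G_\ell$, then
$$\#\Sigma=\sum\frac{n_\ell}{\#\mathrm{Stab}(z)},$$
where $z$ runs over representatives of the orbits. The group $\mathrm{Stab}(z)$ preserves $\zeta_\varphi$, so it acts on the tangent line by $\delta(z)$-th roots of unity. The kernel of this action is an $\ell$-group, and it is trivial for $\ell\ge5$ by Lemma \ref{tame}. For $\ell=3$ take $\Sigma=S$, where $\delta=4$. This gives (1).

Proposition \ref{local} gives the following values of $\delta$.
$$\begin{array}{c|ccc}
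\ell&e(z)=2&e(z)=3&\text{other points}\\\hline
5&2&2&0,4,6\\
7&4&2&0,6,8\\
11&6&4&0,10,12
\end{array}$$
Let $\Sigma$ be the level set of $\delta$ through an elliptic point $z$, taken of order $3$ if possible. Then $n_\ell$ divides $\delta(z)\,\#\Sigma$. We have $\#\Sigma=2$, except that $\#\Sigma=4$ when $\ell=5$ and $p\equiv11\bmod12$. So $n_\ell\mid24$, and $n_\ell\mid4$ in the cases of (2). If $n_\ell=4$, then $\Pi^+$ has index $2$ in a larger lattice, so $X_{ns}^+(p)$ has a nontrivial automorphism. This is impossible by \cite{DLM22}, which proves (2).

In (3) we get $n\mid24$, so $\Lambda$ is good at $5$ and at $7$ by Corollary \ref{criterion}. Now apply (2) with $\ell=7$ if $p\equiv11\bmod12$, in which case $p\ge47$, and with $\ell=5$ otherwise.
\end{proof}

\begin{lem}\label{fiveseven}
The lattice $\Lambda$ is good at $5$ or at $7$.
\end{lem}
\begin{proof}
Suppose not. By Corollary \ref{criterion}, $g(O)=0$ and every non-spherical tuple that occurs has product divisible by $35$. In particular $35\mid n$. Take such a tuple with minimal product. If it had four or more entries, it would consist of four primes, among them $5$ and $7$, and we could drop another one. So it is a triple. An entry divisible by $7$ can be replaced by $7$, and $(5,7,q)$ is never spherical. Hence the triple is $(5,7,q)$ with $q$ prime. Let $P_1,P_2,P_3$ be the corresponding branch points.

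Assume that $(2,5,7)$ does not occur. Then only $P_1$ and $P_2$ can have even period, and $q\ne2$. If $P_1$ has even period, then $(2,7,q)$ occurs and is not spherical. This forces $q=5$, contrary to the assumption. So $P_2$ has even period and $(5,2,q)$ occurs, which in the same way forces $q=3$. A fourth branch point would give a non-spherical tuple $(5,2,3,q')$ of primes, hence $q'=7$, again contrary to the assumption. So there are three periods. Their prime-to-$7$ parts form a spherical triple, which must be $(5,2,3)$. The period at $P_3$ is prime to $7$ by the assumption. So is the period at $P_1$, since $(7,2,3)$ does not occur. Thus the periods are $(5,2\cdot7^j,3)$ with $j\ge1$.

In every case, therefore, $(2,5,7)$ or $(3,5,7)$ occurs, and $\Lambda$ is good at $11$. If $p\ge67$, Lemma \ref{orbits}(3) gives $n=2$, a contradiction. So $p\le59$. For the periods $(5,2\cdot7^j,3)$, formula \eqref{RH} shows that $14\cdot7^j-15$ divides $2g-2$. This number is $83$ or at least $671$, so the table of values of $2g-2$ excludes it. Hence $(2,5,7)$ occurs and $\Lambda$ is good at $3$. By Lemma \ref{orbits}(1) we get $35\mid s_3$, which the same table excludes.
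\end{proof}

\begin{prop}\label{two}
We have $\Lambda_X=\Pi^+$.
\end{prop}
\begin{proof}
By Lemmas \ref{orbits} and \ref{fiveseven}, it remains to exclude the case where $p=41$ and $\Lambda$ is good at $7$ but not at $5$. In that case $g(O)=0$ and some period is divisible by $5$. Since $5\nmid273$, the lattice $\Lambda$ is not good at $3$.

\emph{Step 1: $\chi<1/3$.} We take $\ell=7$ and count supersingular points, in the manner of Ogg \cite{Ogg}. By \eqref{mass} we have $s_7=820$, and the points of $S$ are rational over $\F_{49}$ \cite[Section 1]{Dose}. Since $\Lambda$ is invariant, $X\to O$ is defined over $\Q$. So its reduction $\X_k\to(\widetilde\X/G)_k$ is defined over $\F_7$. The target has genus $0$, hence $\pi^{-1}S$ meets at most $50$ orbits of $G$. Let $d=\deg\pi$. By Cauchy--Schwarz there are at least $(820d)^2/50=13448\,d^2$ pairs $(\gamma,z)$ with $\gamma\in G$ and $z,\gamma z\in\pi^{-1}S$.

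By Lemma \ref{orbits}(2), $G_7$ has $2d$ elements, and each of them contributes $820d$ pairs. By Proposition \ref{first}, each of the other $(n-2)d$ elements contributes at most $2d(820-812)=16d$ pairs. So $13448\le1640+16(n-2)$. This gives $n\ge740$ and $\chi=232/n<1/3$.

\emph{Step 2: the periods are $(2,3,10)$ or $(2,5,6)$.} The numerator of $\chi$ divides $232$. With more than three periods, $\chi<1/3$ leaves only $(2,2,2,5)$, which is excluded because $\chi=3/10$. So there are three periods. If two of them are divisible by $5$, then the third is odd, since $(2,5,5)$ does not occur. One of the two is then even, and $\chi\ge1-\frac13-\frac15-\frac1{10}>\frac13$.

So the periods are $(a,b,c)$ with $5\mid c$, $5\nmid ab$ and $a\le b$. If $a=2$, then $b$ is not divisible by $4$, $7$, $13$ or $158$, by Corollary \ref{criterion}(2). As $\chi<1/3$ and some period is even, the possibilities are
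$$(3,4,5),\ (3,4,10),\ (3,6,5),\ (4,4,5),\ (2,9,10),\ (2,11,10),\ (2,9,15)$$
and the families $(2,b,5)$, $(2,6,c)$, $(3,3,c)$, $(2,3,c)$. For the first six triples the numerator of $\chi$ is $13,19,3,3,13,17$. For the seventh, $\Lambda$ would be good at $5$. For the families we use $n\chi=232$.
\begin{itemize}
\item For $(2,b,5)$ we have $5b\mid n$, so $3b-10$ divides $464$. Thus $b\in\{4,6,13,42,158\}$, and only $b=6$ is allowed.
\item For $(2,6,c)$ and $(3,3,c)$ we have $c\mid n$, so $c-3$ divides $696$. Thus $c\in\{5,15,90,235\}$. If $c\ne5$, then $\Lambda$ is good at $5$. The triple $(3,3,5)$ has no even entry.
\item For $(2,3,c)$, similarly, $c-6$ divides $1392$. Thus $c\in\{10,30,35,180,470\}$. If $c\ne10$, then $\Lambda$ is good at $5$.
\end{itemize}

\emph{Step 3: both cases are impossible.} Now $\Lambda$ is good at $\ell=11$. By Lemma \ref{tame}, the map $\X\to\widetilde\X/G\cong\mathbb P^1_W$ is \'etale outside three disjoint sections, which we may take to be $v=\beta_i$ with $\beta_i\in W$. Over them it has the local form $v-\beta_i=u^{a_i}$.

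For $R\in W[v]$ of degree at most $22$, the formula $\psi(v)=v^{11}+11R$ defines a lifting of Frobenius on $\mathbb P^1_W$ that has no pole, even at infinity. We have
$$\psi(v-\beta_i)=(v-\beta_i)^{11}+11(R-R_i)$$
for polynomials $R_i\in W[v]$ that do not depend on $R$. Given $k_1+k_2+k_3=23$, we can choose $R$ with $R\equiv R_i\bmod(v-\beta_i)^{k_i}$ for all $i$. The pull-back of $\psi$ to $\X$ satisfies $\psi(u)=u^{11}+11y$, where $a_iu^{11(a_i-1)}y\equiv R-R_i\bmod 11$. So $\ord\bar y\ge a_ik_i-11(a_i-1)$.

For $(2,3,10)$ we have $n=3480$. We take $(k_i)=(6,7,10)$, and the lower bounds are $1,-1,1$. For $(2,5,6)$ we have $n=1740$. We take $(k_i)=(5,9,9)$, and the lower bounds are $-1,1,-1$. In both cases $\psi$ has at most $1160$ poles on $\X$, all simple. The canonical lifting has exactly $s_{11}=1366$ poles, by \eqref{mass}. So the two liftings differ modulo $11^2$. But $1160+1366<11\cdot232$, which contradicts Lemma \ref{degree}.
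\end{proof}

\section{Proof of the main results}

\begin{thm}\label{main}
Let $p\ge37$ or $p=13$. Every isomorphism between two unramified covers of $X_{ns}(p)$ is induced by an element of $\SL_2(\Z)$. The lattice $\Pi$ is not arithmetic. If $p\equiv1\bmod 12$, its commensurator is the triangle group $\Delta(2,3,p)$. Otherwise $\Pi$ has index $2$ in its commensurator, and every isomorphism between unramified covers lies over the identity or over $w$.
\end{thm}
\begin{proof}
If $p\equiv1\bmod12$, there are no elliptic points and all cusps have width $p$. So the $j$-map exhibits $\Pi$ as a subgroup of $\Delta(2,3,p)$. This group is maximal \cite{Sing}, and it is not arithmetic for $p\ge13$ \cite{Tak}. By Margulis' theorem it is $\Comm(\Pi)$.

Let $p\not\equiv1\bmod12$, so that $\Lambda_X=\Pi^+$ by Proposition \ref{two}. Suppose that $\Pi$ is arithmetic. By Proposition \ref{canonical}, $X_{ns}^+(p)$ is dominated by a connected Shimura curve of squarefree Eichler level. Fix a place of $\overline\Q$ over $p$, let $\mathfrak p$ be the prime of $L$ below it, and add a sufficiently fine level structure away from $\mathfrak p$. The resulting connected curve has a semistable model of one of three kinds.
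\begin{itemize}
\item If $\mathfrak p$ divides neither the level nor the discriminant, the model is smooth \cite{Car}.
\item If $\mathfrak p$ divides the level, its special fibre has two components \cite{Car,Jar}.
\item If $\mathfrak p$ divides the discriminant, all the components are rational \cite{Dri,Var}.
\end{itemize}
For $L=\Q$ the first two statements are in \cite{Buz}. In each case at most two components have positive genus. The number of such components cannot decrease in a finite cover, because the valuation defined by a component extends to the cover, and its residue curve still has positive genus. On the other hand, by Edixhoven and Parent \cite[Section 3]{EP}, the semistable reduction of $X_{ns}^+(p)$ at $p$ has a component isomorphic to $y^2=x(x^{(p+1)/2}+1)$ for every supersingular invariant other than $0$ and $1728$. There are $\lfloor p/12\rfloor\ge3$ of these, a contradiction. So $\Pi$ is not arithmetic, and $\Comm(\Pi)=\Lambda_X=\Pi^+$.

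In both cases $\Comm(\Pi)$ preserves $m$ and the function $j$. By Lemma \ref{translate}, every isomorphism between unramified covers is induced by an element of $\SL_2(\R)$. This element preserves $j$, so it lies in $\SL_2(\Z)$.
\end{proof}

For general $\Gamma$ we need to know that cusps and elliptic points are scarce. Much more general estimates of this kind are known \cite{FL}. We include a short proof of the one we use.

\begin{lem}\label{few}
We have $e_2+e_3+e_\infty=O(\mu^{14/15})$, uniformly in the congruence subgroup $\Gamma$.
\end{lem}
\begin{proof}
Let $V=\C[\SL_2(\Z)/\Gamma]$ and $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $e_\infty=\dim V^T$, and $e_2,e_3$ are the traces on $V$ of elements $\gamma$ of order $4$ and $6$. Let $\rho$ be an irreducible constituent of $V$, of exact level $d$. By Wohlfahrt's theorem \cite{Wohl}, $\rho(T)$ has order $d$. As $\rho$ is a tensor product over the primes dividing $d$, some eigenvalue $\xi$ of $\rho(T)$ has order $d$. Conjugating by diagonal matrices, we see that $\xi^{a^2}$ is an eigenvalue for every unit $a$ modulo $d$. Hence $\dim\rho\ge d^{1-o(1)}$.

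Next, $(\dim\rho^T)^2$ is at most the number of orbits of $T$ on the primitive vectors of $(\Z/d\Z)^2$, which is at most $\sum_{y\bmod d}\gcd(y,d)=d^{1+o(1)}$. Also $|\mathrm{tr}\,\rho(\gamma)|^2$ is at most the order of the centralizer of $\gamma$ in $\SL_2(\Z/d\Z)$. This is the norm one group of $(\Z/d\Z)[\gamma]$, of order $d^{1+o(1)}$. So $\rho$ contributes $O(d^{-1/3}\dim\rho)$ to each of the three numbers. The constituents of level $d$ have total dimension at most $d^3$. Separating the levels $d\le\mu^{1/5}$ from the others, we obtain the bound $O(\mu^{4/5}+\mu^{14/15})$.
\end{proof}

\begin{thm}\label{general}
There is a constant $g_0$ such that, for every congruence subgroup $\Gamma$ for which $X_\Gamma$ has genus at least $g_0$, every isomorphism between two unramified covers of $X_\Gamma$ is modular. In particular $\Pi$ is not arithmetic.
\end{thm}
\begin{proof}
Let $g$, and hence $\mu$, be large. Put $\Lambda=\Lambda_X$ and $n=[\Lambda:\Pi]$. By \eqref{genus} and \eqref{RH} we have $n\le7\mu$. The level is the width of some cusp \cite{Larcher}, so $N\le\mu$. Thus $nN$ has a bounded number of prime factors exceeding $\mu^{1/20}$. Choose a prime $\ell\equiv1\bmod12$ between $\mu^{1/20}$ and $2\mu^{1/20}$ that does not divide $nN$. It is admissible by \eqref{adm} and Lemma \ref{few}, and $\Lambda$ is good at $\ell$ by Corollary \ref{criterion}. Proposition \ref{exact}, applied to $\widetilde\X$, gives $\Lambda\subset\mathcal M$. If $\Pi$ is not arithmetic, then $\Comm(\Pi)=\mathcal M$ and Lemma \ref{translate} finishes the proof.

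Suppose that $\Pi$ is arithmetic. Call two torsion-free lattices \emph{linked} if they have a common subgroup of finite index such that both resulting covers extend to finite \'etale maps of $W$-curves. This relation is transitive, by (A) and fibre products. By Proposition \ref{exact}, if $\Pi$ is linked to $\gamma^{-1}\Pi\gamma$, then $\gamma\in\mathcal M$.

The degree $[L:\Q]$ is at most linear in the logarithm of the covolume of $\Pi$ \cite[Section 3]{BGLS}, so it is $O(\log\mu)$. Hence the $\ell$-th roots of unity generate an extension of $L$ of degree greater than $2$. By Chebotarev's theorem there is a prime $\q$, split in $D$ and with $c_\q$ a vertex, whose norm is not $0$ or $\pm1$ modulo $\ell$. Then $\Lambda$ embeds in $\PGL_2(\mathcal O_\q)$, a profinite group of order prime to $\ell$. Let $\Lambda_i\subset\Lambda$ be the kernel of reduction modulo $\q^i$, and fix $i$ such that $\Lambda_i$ is torsion-free.

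By (B), the curve $\HH/(\widetilde\Pi\cap\Lambda_i)$ extends to a finite \'etale cover of $\widetilde\X$. The group $\Lambda_i/(\widetilde\Pi\cap\Lambda_i)$ acts on this $W$-curve, freely on the generic fibre. By (A), the fixed locus of a nontrivial automorphism is a Cartier divisor not containing the special fibre, so it is flat over $W$. Hence the action is free everywhere, and $\Pi$ is linked to $\Lambda_i$.

Let $\gamma\in\Comm(\Pi)$ fix $c_{\q'}$ for all $\q'\ne\q$. For large $i'$, the group $\Lambda_i\cap\gamma^{-1}\Lambda_i\gamma$ contains both $\Lambda_{i'}$ and $\gamma^{-1}\Lambda_{i'}\gamma$. By (A) and (B), it follows that $\Lambda_i$ is linked to $\gamma^{-1}\Lambda_i\gamma$. So $\Pi$ is linked to $\gamma^{-1}\Pi\gamma$, and $\gamma\in\mathcal M$. By strong approximation, the group of all such $\gamma$ has unbounded orbits on $\mathcal T_\q$. This is impossible, since $\Pi$ fixes $c_\q$ and has finite index in $\mathcal M$.
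\end{proof}

\begin{thebibliography}{DFGS14}

\bibitem[Bar10]{Baran} B.~Baran, \emph{Normalizers of non-split Cartan subgroups, modular curves, and the class number one problem}, J. Number Theory \textbf{130} (2010), 2753--2772.

\bibitem[BGLS10]{BGLS} M.~Belolipetsky, T.~Gelander, A.~Lubotzky, and A.~Shalev, \emph{Counting arithmetic lattices and surfaces}, Ann. of Math. \textbf{172} (2010), 2197--2221.

\bibitem[BLR90]{BLR} S.~Bosch, W.~L\"utkebohmert, and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Bor81]{Borel} A.~Borel, \emph{Commensurability classes and volumes of hyperbolic $3$-manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{8} (1981), 1--33.

\bibitem[Buz97]{Buz} K.~Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. \textbf{87} (1997), 591--612.

\bibitem[Car86]{Car} H.~Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. \textbf{59} (1986), 151--230.

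\bibitem[CC+85]{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker, and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem[DFGS14]{DFGS} V.~Dose, J.~Fern\'andez, J.~Gonz\'alez, and R.~Schoof, \emph{The automorphism group of the non-split Cartan modular curve of level 11}, J. Algebra \textbf{417} (2014), 95--102.

\bibitem[DLM22]{DLM22} V.~Dose, G.~Lido, and P.~Mercuri, \emph{Automorphisms of Cartan modular curves of prime and composite level}, Algebra Number Theory \textbf{16} (2022), 1423--1461.

\bibitem[DLM26]{DLM26} V.~Dose, G.~Lido, and P.~Mercuri, \emph{Automorphisms of general modular curves}, arXiv:2610.08998 (2026).

\bibitem[DM69]{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[Dos16]{Dose} V.~Dose, \emph{On the automorphisms of the nonsplit Cartan modular curves of prime level}, Nagoya Math. J. \textbf{224} (2016), 74--92; first arXiv version, March 2015.

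\bibitem[Dri76]{Dri} V.~G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. \textbf{10} (1976), 107--115.

\bibitem[EP21]{EP} B.~Edixhoven and P.~Parent, \emph{Semistable reduction of modular curves associated with maximal subgroups in prime level}, Doc. Math. \textbf{26} (2021), 231--269.

\bibitem[FL18]{FL} T.~Finis and E.~Lapid, \emph{An approximation principle for congruence subgroups}, J. Eur. Math. Soc. \textbf{20} (2018), 1075--1138.

\bibitem[Gon17]{Gon} J.~Gonz\'alez, \emph{Constraints on the automorphism group of a curve}, J. Th\'eor. Nombres Bordeaux \textbf{29} (2017), 535--548.

\bibitem[Iha74]{Ihara} Y.~Ihara, \emph{On the differentials associated to congruence relations and the Schwarzian equations defining uniformizations}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{21} (1974), 309--332.

\bibitem[Jar99]{Jar} F.~Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. \textbf{116} (1999), 39--79.

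\bibitem[Kat73]{Katz73} N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. 350, Springer, 1973, 69--190.

\bibitem[Kat81]{Katz81} N.~M. Katz, \emph{Serre--Tate local moduli}, Lecture Notes in Math. 868, Springer, 1981, 138--202.

\bibitem[KM85]{KatzMazur} N.~M. Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton University Press, 1985.

\bibitem[KM88]{KenMom} M.~A. Kenku and F.~Momose, \emph{Automorphism groups of the modular curves $X_0(N)$}, Compositio Math. \textbf{65} (1988), 51--80.

\bibitem[Lar82]{Larcher} H.~Larcher, \emph{The cusp amplitudes of the congruence subgroups of the classical modular group}, Illinois J. Math. \textbf{26} (1982), 164--172.

\bibitem[LL99]{LL} Q.~Liu and D.~Lorenzini, \emph{Models of curves and finite covers}, Compositio Math. \textbf{118} (1999), 61--102.

\bibitem[Mac69]{Macbeath} A.~M. Macbeath, \emph{Generators of the linear fractional groups}, Proc. Sympos. Pure Math. 12, Amer. Math. Soc., 1969, 14--32.

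\bibitem[Mar91]{Margulis} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Maz78]{Mazur} B.~Mazur, \emph{Rational isogenies of prime degree}, Invent. Math. \textbf{44} (1978), 129--162.

\bibitem[Moc96]{Moc96} S.~Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. Res. Inst. Math. Sci. \textbf{32} (1996), 957--1152.

\bibitem[Moc98]{Moc98} S.~Mochizuki, \emph{Correspondences on a hyperbolic curve}, J. Pure Appl. Algebra \textbf{131} (1998), 227--244.

\bibitem[Ogg74]{Ogg} A.~P. Ogg, \emph{Hyperelliptic modular curves}, Bull. Soc. Math. France \textbf{102} (1974), 449--462.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sin72]{Sing} D.~Singerman, \emph{Finitely maximal Fuchsian groups}, J. London Math. Soc. (2) \textbf{6} (1972), 29--38.

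\bibitem[Tak77]{Tak} K.~Takeuchi, \emph{Arithmetic triangle groups}, J. Math. Soc. Japan \textbf{29} (1977), 91--106.

\bibitem[Var98]{Var} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. \textbf{49} (1998), 75--113.

\bibitem[Woh64]{Wohl} K.~Wohlfahrt, \emph{An extension of F.~Klein's level concept}, Illinois J. Math. \textbf{8} (1964), 529--535.

\end{thebibliography}

\end{document}
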